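\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathscr A}
\newcommand{\cB}{\mathscr B}
\newcommand{\cD}{\mathscr D}
\newcommand{\cF}{\mathscr F}
\newcommand{\cK}{\mathscr K}
\newcommand{\cN}{\mathscr N}
\newcommand{\cQ}{\mathscr Q}
\newcommand{\cT}{\mathscr T}
\newcommand{\cU}{\mathscr U}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\bsa}{\cB^{\sa}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\diag}{diag}
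\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}

\begin{document}

\title[Fredholm operators with fixed domain and nest algebras]
{The Homotopy Type of Spaces of Self--adjoint Fredholm Operators with Fixed
Domain and the Connectedness Problem for Nest Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the space of self--adjoint Fredholm operators with a fixed domain
$W\subset H$, in the norm of maps $W\to H$, is homotopy equivalent to the space
of projections in the Calkin quotient of an explicit $C^*$--algebra. No
assumption on $W$ is needed. If $W$ is compactly embedded, the path components
are classified by the growth of the eigenvalues.

Already for positive operators this question is equivalent to the
connectedness problem for algebras of triangular operators, which we solve. The
invertible group of every nest algebra on a separable complex Hilbert space is
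connected, and the invertible elements with unit diagonal in the algebra of upper
triangular operators on $\ell^2$ form a contractible group. The proof rests on
the theorem of Marcus, Spielman, and Srivastava.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, Hilbert spaces are complex and separable. Atiyah and Singer
\cite{AS} identified the space of bounded self--adjoint Fredholm operators, up
to homotopy, with the space of projections in the Calkin algebra $\cB/\cK$.
One of its three components classifies the functor $K^1$, and the spectral flow
maps the fundamental group of this component isomorphically onto $\Z$.

For unbounded operators the answer depends on the metric. Lesch \cite{Les}
studies the spectral flow for three of them. For the Riesz metric he shows that
the homotopy type is that of the bounded case. For the graph metric he posed the
question as a problem; the answer is due to Joachim \cite{Joa}, see also
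Prokhorova \cite{Pro}. This paper is about the third metric.

Fix a self--adjoint operator $D$ in $H$ and give $W:=\cD(D)$ the graph norm.
Let $\bsa(W,H)$ be the set of self--adjoint operators with domain $W$, with the
metric
\[
   d_W(T_1,T_2):=\|T_1-T_2\|_{W\to H}.
\]
As in \cite{Les} the prefix $\cF$ stands for the Fredholm elements and the
prefix $G$ for the invertible ones. This is the setting of Robbin and Salamon
\cite{RS} and of Floer theory. In \cite[Sec.~5.5]{Les} it is left open whether
the operators in $\cF\bsa(W,H)$ which are neither essentially positive nor
essentially negative form a connected set. The uniqueness theorem for the
spectral flow is stated there with a stronger normalization for this reason.

Two partial results are known when $W\hookrightarrow H$ is compact. Kronheimer
and Mrowka \cite[Sec.~33.1]{KM} prove a Kuiper theorem for the pair $(W,H)$,
under a growth condition on the eigenvalues, and apply it to families of
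self--adjoint operators. Frauenfelder and Weber \cite{FW} show that a closely
related space of Floer Hessians has infinitely many components, distinguished by
the growth of the positive and of the negative eigenvalues. They ask whether the
operators of given growth form a connected set.

To state our result put
\begin{equation}\label{G1.1}
   H_n:=\im 1_{[4^{n-1},4^n)}\bigl((I+D^2)^{1/2}\bigr),\quad n\ge 1,
   \qquad \Lambda:=\bigoplus_n 2^nI_{H_n}.
\end{equation}
Then $W=\cD(\Lambda^2)$. A bounded operator is a \emph{band operator} if its
matrix with respect to $H=\bigoplus H_n$ has only finitely many non--zero
diagonals. The norm closure $\cA$ of the band operators is a $C^*$--algebra
which contains the compact operators $\cK$.

\begin{theorem}\label{ThmA}
For every $D$ the map $T\mapsto\Lambda^{-1}T\Lambda^{-1}$ defines homotopy
equivalences
\[
   \cF\bsa(W,H)\longrightarrow \cF\cA^{\sa},\qquad
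   G\bsa(W,H)\longrightarrow G\cA^{\sa}.
\]
Hence $\cF\bsa(W,H)$ is homotopy equivalent to the space of projections in
$\cA/\cK$, and $G\bsa(W,H)$ to the space of projections in $\cA$.
\end{theorem}

For bounded $D$ we have $\cA=\cB$, and this is the statement recalled at the
beginning. The next theorem answers the question of Frauenfelder and Weber for
the spaces of \cite{Les}.

\begin{theorem}\label{ThmB}
Let $W\hookrightarrow H$ be compact.
\begin{enumerate}
\item $T,T'\in G\bsa(W,H)$ lie in the same path component of $G\bsa(W,H)$ if
and only if their eigenvalues, repeated according to multiplicity, can be
enumerated such that $C^{-1}\le\lambda_j'/\lambda_j\le C$ for some $C\ge1$ and
all $j$.
\item $T,T'\in\cF\bsa(W,H)$ lie in the same path component of $\cF\bsa(W,H)$ if
and only if this can be achieved for all but finitely many $j$.
\end{enumerate}
\end{theorem}

The main difficulty is present already for positive operators. Convex
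combinations of operators with domain $W$ need not be self--adjoint on $W$, so
convexity is not available. In fact the positive part of $G\bsa(W,H)$ has the
homotopy type of a group of triangular operators (Remark~\ref{S5.3}). Thus one
is forced to answer a well--known question from the theory of
non--self--adjoint operator algebras. Recall that a \emph{nest} $\cN$ is a chain
of closed subspaces of $H$ which contains $0$ and $H$ and is closed under
intersections and closed spans. The \emph{nest algebra} $\cT(\cN)$ consists of
the bounded operators which leave every member of $\cN$ invariant \cite{Dav}.

\begin{problem}
Is the invertible group of a nest algebra connected?
\end{problem}

The basic case is the algebra of upper triangular operators on $\ell^2(\N)$.
The obvious path $(r^{j-i}A_{ij})$, $0\le r\le1$, is in general not norm
continuous at $r=1$. The Toeplitz operators in this algebra form a copy of
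$H^\infty$, whose invertible group is disconnected. Pitts \cite{Pit2} showed that
a proposed counterexample lies in the identity component. Davidson and Orr
\cite{DO} proved connectedness for nests of infinite multiplicity, and Davidson,
Orr, and Pitts \cite{DOP} for nests without isolated atoms of finite dimension.
To our knowledge the basic case has remained open. We prove:

\begin{theorem}\label{ThmC}\hfill
\begin{enumerate}
\item Let $H=\bigoplus_{n\ge1}H_n$ be any orthogonal decomposition and let $\cT$
be the algebra of block upper triangular operators. Then the group of invertible
elements of $\cT$ with diagonal $I$ is contractible.
\item The invertible group of every nest algebra is connected.
\end{enumerate}
\end{theorem}

Part (2) is deduced from part (1) and the theorem of \cite{DOP}. We make no claim
about higher homotopy groups for general nests, nor about real Hilbert spaces.

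The idea of the proof is as follows. Suppose that $A$ and $A^{-1}$ are upper
triangular with diagonal $I$ and have norm at most $e^\eps$. Then $A$ need not be
close to $I$, but every row of $A-I$ has length $O(\eps)$. By the theorem with
which Marcus, Spielman, and Srivastava \cite{MSS} solved the Kadison--Singer
problem, $A$ can therefore be deformed into an operator which involves only one
coordinate out of $k$, as long as $k\ll\eps^{-2}$. This worsens the norm bound.
The Cholesky factorization restores it at the price of $O(1/\eps)$ factors, which
we place side by side. Since $\eps^{-1}\ll\eps^{-2}$, we end up with the original
bound on half of the coordinates. This can be repeated indefinitely, and an
Eilenberg swindle shows that $A$ is connected to $I$.

The paper is organized as follows. Section~\ref{sec2} contains elementary facts
about triangular operators. In Section~\ref{sec3} we carry out the argument just
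described inside a $C^*$--algebra of sequences, where Bott periodicity takes care
of the higher homotopy groups. Theorem~\ref{ThmC} is proved in
Section~\ref{sec4}, and Theorems~\ref{ThmA} and~\ref{ThmB} in Section~\ref{sec5}.
The Appendix derives the form of the result of \cite{MSS} which we use.

\section{Triangular operators}\label{sec2}

\subsection*{Notations}
Let $\N=\{1,2,\dots\}$ and $H=\bigoplus_{n\in\N}H_n$, where $H_n=0$ is allowed.
Let $E_n$ be the projection onto $H_n$ and $P_n:=E_1+\dots+E_n$. We write
\begin{align*}
 \cT&\quad\text{for the bounded operators leaving every $P_nH$ invariant},\\
 \Delta&\quad\text{for the diagonal map } A\mapsto\textstyle\sum_nE_nAE_n,\\
 \cT_0&\quad\text{for the kernel of $\Delta$ in $\cT$},\\
 G\cT&\quad\text{for the elements of $\cT$ which have an inverse in $\cT$},\\
 \Gamma&\quad\text{for the group } G\cT\cap(I+\cT_0).
\end{align*}
On $\cT$ the map $\Delta$ is a contractive homomorphism. For $A\in G\cT$ put
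$\widehat A:=A\Delta(A)^{-1}\in\Gamma$. If all $H_n$ are equal to one space $K$,
i.e. $H=\ell^2(\N,K)$, we write $\Gamma(K)$.

For an invertible operator $A$ let
\[
   \rho(A):=\log\max\bigl(\|A\|,\|A^{-1}\|\bigr).
\]
Then $\rho(AB)\le\rho(A)+\rho(B)$, and for $A\in G\cT$ we have
$\rho(\Delta(A))\le\rho(A)$ and $\rho(\widehat A)\le2\rho(A)$. The polar
decomposition gives
\begin{gather}
   \|A^*-A^{-1}\|\le2\sinh\rho(A),\label{G2.1}\\
   \rho(AB^{-1})\le\delta\iff
   e^{-2\delta}B^*B\le A^*A\le e^{2\delta}B^*B.\label{G2.2}
\end{gather}

The first lemma is the classical Cholesky factorization. The second is a
quantitative version, for our nests, of Pitts' result \cite{Pit1} on idempotents
in nest algebras.

\begin{lemma}\label{S2.1}
For every positive invertible $Q$ there is a unique $C\in G\cT$ with $C^*C=Q$
and $\Delta(C)>0$.
\end{lemma}

\begin{proof}
The space $Q^{1/2}P_nH\ominus Q^{1/2}P_{n-1}H$ has the same dimension as $H_n$.
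Hence there is a unitary $U$ such that $C:=UQ^{1/2}$ maps every $P_nH$ onto
itself. Multiplying $U$ by a diagonal unitary we achieve $\Delta(C)>0$.
Uniqueness holds because a unitary in $G\cT$ is diagonal.
\end{proof}

\begin{lemma}\label{S2.2}
Let $e\in\cT$ be an idempotent such that $p:=\Delta(e)$ is self--adjoint and
$\delta:=\|e-e^*\|<1$. Then there is an $S\in\Gamma$ with $eS=Sp$ and
$\rho(S)\le-\log(1-\delta)$.
\end{lemma}

\begin{proof}
$E_n$ maps $eP_nH$ onto $pH_n$ with kernel $eP_{n-1}H$. Hence there is a unitary
$V_1:pH\to eH$ which maps $pP_nH$ onto $eP_nH$ for every $n$. Choose
$V_2:(I-p)H\to(I-e)H$ likewise. Then $V:=V_1p+V_2(I-p)$ lies in $G\cT$ and
$eV=Vp$. Regarding $V_1,V_2$ as isometries into $H$ we have
$V_1^*V_2=V_1^*(e^*-e)V_2$, so $\|V^*V-I\|\le\delta$. Finally $\Delta(V)$
commutes with $p$, and we may take $S:=\widehat V$.
\end{proof}

\begin{lemma}\label{S2.3}
If $a,b\in\cT_0$ and $\|a^*-b\|\le\eps$, then $\|E_na\|\le\eps$ and
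$\|aE_n\|\le\eps$ for all $n$.
\end{lemma}

\begin{proof}
We have $E_na=E_n(a-b^*)(I-P_n)$ and $aE_n=P_{n-1}(a-b^*)E_n$.
\end{proof}

\section{Sequences of almost unitary triangular operators}\label{sec3}

\subsection{The algebra $\cQ$}
In this section $H=\ell^2(\N,K)$ with an arbitrary Hilbert space $K\ne0$. Let
$\cB_\infty$ be the $C^*$--algebra of bounded sequences $(a_\nu)$ in $\cB(H)$
modulo null sequences.

\begin{dfn}
$\cQ=\cQ(K)\subset\cB_\infty$ is the set of classes of bounded sequences
$a_\nu\in\cT_0$ with $\dist(a_\nu^*,\cT_0)\to0$. We denote by $\cU(\cQ)$ the
group of unitaries in $I+\cQ$.
\end{dfn}

$\cQ$ is the intersection of a closed subalgebra of $\cB_\infty$ with its
adjoint. So it is a $C^*$--algebra. It does not contain $I$, and
$M_r(\cQ(K))=\cQ(K^r)$.

By \eqref{G2.1} a sequence $A_\nu\in\Gamma(K)$ with $\rho(A_\nu)\to0$ defines an
element of $\cU(\cQ)$. Conversely, let $A_\nu\in I+\cT_0$ represent
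$u\in\cU(\cQ)$. Since $u^{-1}=u^*$ also has a representative in $I+\cT_0$, we have
$A_\nu\in\Gamma(K)$ for large $\nu$, and $\rho(A_\nu)\to0$. Finitely many terms
of a sequence will be ignored without further notice.

We use the following standard fact. Let $x\in\cQ$ and let $x=w|x|$ be the polar
decomposition in a faithful representation of $\cB_\infty$. Then
\begin{equation}\label{G3.1}
   wb\in\cQ\quad\text{and}\quad w^*wb=b
   \qquad\text{for all } b\in\overline{|x|\cQ}.
\end{equation}

\begin{lemma}\label{S3.2}
Let $a\in\cQ$ be represented by $a_\nu\in\cT_0$, and let $b_\nu\in\cT_0$ satisfy
$\|a_\nu^*-b_\nu\|\le\eps_\nu$. Let $k_\nu\to\infty$ be powers of $2$ with
$k_\nu\eps_\nu^2\to0$.
\begin{enumerate}
\item There is an $x\in\cQ$ with $x^*x=a^*a$ and $a^*x=0$.
\item There is a $y\in\cQ$ with $y^*y=a^*a$ and
$\im y_\nu\subset\ell^2(k_\nu\N,K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
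We work with the representatives and suppress the index $\nu$. After scaling we
may assume $\|a\|^2\le1/2$. Divide $\N$ into the \emph{windows}
$J_j:=\{(j-1)k+1,\dots,jk\}$, and let $(f_\beta)$ be an orthonormal basis of $K$.

(1) By Lemma~\ref{S2.3} the vectors $a^*(e_n\otimes f_\beta)$ have length at most
$\eps$. We apply Proposition~\ref{SA.2} to them, with the blocks
$J_j\times\{\beta\}$. It selects one basis vector from each block such that the
projection $\Pi$ onto the selected vectors satisfies
\[
   \|k\,a^*\Pi a-a^*a\|\le20\sqrt k\,\eps\longrightarrow0.
\]
Put $x:=\sqrt k\,\Pi a$ and $x':=\sqrt k\,b\Pi$. Both lie in $\cT_0$, the
sequence $x$ is bounded, and $\|x^*-x'\|\le\sqrt k\,\eps\to0$. So $x$ defines an
element of $\cQ$ with $x^*x=a^*a$. Moreover $a^*x=k^{-1/2}x^*x\to0$.

(2) Let $E_J:=\sum_{n\in J}E_n$ and $\Delta_k(z):=\sum_jE_{J_j}zE_{J_j}$. By
Lemma~\ref{S2.3} we have, uniformly over all windows $J$,
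\[
   \|xE_J\|^2\le\|aE_J\|^2+o(1)\le k\eps^2+o(1).
\]
Hence $\Delta_k(x)\to0$, and then also $\Delta_k(x')\to0$. Let $V$ be the partial
isometry with $V^*V=\Pi$ which sends the vector selected from
$J_j\times\{\beta\}$ to $e_{jk}\otimes f_\beta$. It commutes with all $E_{J_j}$.
The operators
\[
   y:=V\bigl(x-\Delta_k(x)\bigr),\qquad y':=\bigl(x'-\Delta_k(x')\bigr)V^*
\]
are strictly upper triangular with respect to the windows, so they lie in
$\cT_0$. We have $y^*-y'\to0$ and $y^*y-x^*x\to0$.
\end{proof}

\subsection{Deformation onto half of the coordinates}
For an infinite set $X\subset\N$ and $A\in\Gamma(K)$ let $\iota_X(A)\in\Gamma(K)$
be obtained by transporting $A$ to $\ell^2(X,K)$ along the increasing bijection
$\N\to X$ and extending by the identity. The sets
\[
   X_l:=\{2^l(2j-1)\mid j\in\N\},\qquad l=0,1,2,\dots,
\]
form a partition of $\N$. We abbreviate $\iota_l:=\iota_{X_l}$. Thus $\iota_0$
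places an operator on the odd coordinates.

The point of the next lemma is that $A'_\nu$ obeys the same bound as $A_\nu$.

\begin{lemma}\label{S3.3}
Let $A_\nu\in\Gamma(K)$ with $\rho(A_\nu)\le\eps_\nu$, where $0<\eps_\nu\to0$.
Then there are $A'_\nu\in\Gamma(K)$ with $\rho(A'_\nu)\le\eps_\nu$ such that
$(A_\nu\oplus I)$ and $(\iota_0(A'_\nu)\oplus I)$ are connected by a path in
$\cU(M_2(\cQ))$.
\end{lemma}

\begin{proof}
Choose powers of two $k_\nu$ with
$\eps_\nu^{-3/2}\le k_\nu<2\eps_\nu^{-3/2}$. Then
\begin{equation}\label{G3.2}
   k_\nu\eps_\nu^2\to0,\qquad k_\nu\eps_\nu\to\infty.
\end{equation}

(1) Let $u=I+a\in\cU(\cQ)$ be the class of $(A_\nu)$. In view of \eqref{G2.1},
Lemma~\ref{S3.2}\,(2) applies with $b_\nu=A_\nu^{-1}-I$. Let $y=w|a|$ be the polar
decomposition of the resulting element. Since $a$ is normal, $a$ and $a^*$ lie in
$\overline{|a|\cQ}$. By \eqref{G3.1},
\[
   I+\begin{pmatrix}\cos t\\ w\sin t\end{pmatrix}a
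     \begin{pmatrix}\cos t& w^*\sin t\end{pmatrix},\qquad0\le t\le\pi/2,
\]
is a path in $\cU(M_2(\cQ))$ from $u\oplus I$ to $I\oplus u'$, where
$u':=I+waw^*$. A rotation connects $I\oplus u'$ to $u'\oplus I$. The element
$waw^*$ is unchanged by compression to $\ell^2(k_\nu\N,K)$. Hence $u'$ is
represented by $\iota_{k_\nu\N}(B_\nu)$ with $B_\nu\in\Gamma(K)$ and
$\rho(B_\nu)\to0$.

(2) We suppress $\nu$ again. Writing $n=(j-1)k+i$ with $1\le i\le k$ identifies
$H$ with $\ell^2(\N,K)\otimes\C^k$, and
$\iota_{k\N}(B)=\diag(I,\dots,I,B)$. For any $B_1,\dots,B_k\in\Gamma(K)$ the
operator $\diag(B_1,\dots,B_k)$ and all its conjugates under $U(k)$ lie in
$\Gamma(K)$. Every element of $U(k)$ is joined to $I$ by a path of length at most
$\pi$, whatever $k$ is. Therefore permuting the entries of a sequence of such
diagonal operators does not change its path component in $\cU(\cQ)$.

Put $m:=k/2$ and $[B_1,\dots,B_m]:=\diag(B_1,I,B_2,I,\dots,B_m,I)$. These
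operators lie in the image of $\iota_0$. By Lemma~\ref{S2.1} there are
$C_i\in G\cT$ with positive diagonal and
\[
   C_i^*C_i=(B^*B)^{i/m},\qquad0\le i\le m.
\]
Then $C_0=I$, $C_m=B$, and $\rho(C_i)\le\rho(B)$. The quotients
$R_i:=C_iC_{i-1}^{-1}$ satisfy $\rho(R_i)\le\rho(B)/m$. Since $\Delta(C_i)$ is
positive and $\rho(\Delta(C_i))\le\rho(B)\to0$, the diagonals of $C_i$ and $R_i$
tend to $I$ uniformly in $i$. So we may replace these operators by
$\widehat C_i,\widehat R_i\in\Gamma(K)$ without changing any class in
$\cB_\infty$. Denoting homotopy in $\cU(\cQ)$ by $\sim$ we find
\begin{align*}
  u'&\sim[I,\dots,I,B]=[C_1,\dots,C_m]\,[C_1,\dots,C_{m-1},I]^{-1}\\
    &\sim[C_1,\dots,C_m]\,[I,C_1,\dots,C_{m-1}]^{-1}
     =[\widehat R_1,\dots,\widehat R_m]=:\iota_0(A').
\end{align*}
By \eqref{G3.2} we have $\rho(A')\le2\rho(B)/m\le\eps$ for large $\nu$.
\end{proof}

In order to iterate we need a uniform version. Call $A,B\in\Gamma(K)$
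\emph{$(\ell,\eta)$--linked} if there are $Z_0,\dots,Z_\ell\in\Gamma(K^2)$ with
\[
  Z_0=A\oplus I,\quad Z_\ell=B\oplus I,\quad
  \rho(Z_i)\le\eta,\quad\|Z_i-Z_{i-1}\|\le1.
\]
Two elements of $\cU(M_2(\cQ))$ at distance at most $1$ are homotopic. So if
$A_\nu$ and $B_\nu$ are $(\ell,\eta_\nu)$--linked with $\eta_\nu\to0$, then the
two sequences have the same class in $K_1(\cQ)$.

\begin{cor}\label{S3.4}
There is an $\ell$ with the following property. For every $\eta>0$ there is an
$\eps_0>0$ such that for $0<\eps\le\eps_0$ every $A\in\Gamma(K)$ with
$\rho(A)\le\eps$ is $(\ell,\eta)$--linked to $\iota_0(A')$ for some
$A'\in\Gamma(K)$ with $\rho(A')\le\eps$.
\end{cor}

\begin{proof}
Otherwise every $\ell$ has an $\eta_\ell>0$ for which there are counterexamples
$(\eps,A)$ with arbitrarily small $\eps$. Form a sequence $(\eps_\nu,A_\nu)$ with
$\eps_\nu\to0$ which contains infinitely many counterexamples for each $\ell$.
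Divide the path given by Lemma~\ref{S3.3} into some number $\ell$ of steps of size
at most $1/2$. Representatives of the division points show that $A_\nu$ and
$\iota_0(A_\nu')$ are $(\ell,\eta_\ell)$--linked for all large $\nu$, a
contradiction.
\end{proof}

\subsection{The unitary group of $\cQ$}

\begin{prop}\label{S3.5}
$K_0(\cQ)=K_1(\cQ)=0$.
\end{prop}

\begin{proof}
(1) Every element of $K_0(\cQ)$ has the form $[p]-[p_0]$, where
$p\in M_r(\cQ+\C I)$ is a projection with scalar part $p_0$. By the holomorphic
functional calculus in the triangular algebra of $\ell^2(\N,K^r)$, we can
represent $p$ by triangular idempotents $e_\nu$ with $\Delta(e_\nu)=p_0$. Since
$\|e_\nu-e_\nu^*\|\to0$, Lemma~\ref{S2.2} yields an $S\in\cU(M_r(\cQ))$ with
$p=Sp_0S^*$. Hence $K_0(\cQ)=0$.

(2) Since $M_r(\cQ(K))=\cQ(K^r)$ and $K$ is arbitrary, it suffices to show that
every $u\in\cU(\cQ)$ is trivial in $K_1(\cQ)$. Represent $u$ by
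$A_\nu\in\Gamma(K)$ with $\rho(A_\nu)\le\eps_\nu$, where $0<\eps_\nu\to0$. By
Corollary~\ref{S3.4} there are $\eta_\nu\to0$ such that for each $\nu$ we can
choose recursively
\[
   A^{(0)}:=A_\nu,\ A^{(1)},\ A^{(2)},\ \ldots\in\Gamma(K),
   \qquad\rho(A^{(l)})\le\eps_\nu,
\]
with $A^{(l)}$ being $(\ell,\eta_\nu)$--linked to $\iota_0(A^{(l+1)})$. Consider
\[
   \mathbf A:=\prod_{l\ge0}\iota_l(A^{(l+1)}),\qquad
   \mathbf B:=\prod_{l\ge0}\iota_l\iota_0(A^{(l+2)}),\qquad
   \mathbf C:=\prod_{l\ge0}\iota_{l+1}(A^{(l+2)}).
\]
In each product the factors act on disjoint sets of coordinates. So these are
direct sums, they lie in $\Gamma(K)$, and they satisfy $\rho\le\eps_\nu$. We
denote the classes of the corresponding sequences in $K_1(\cQ)$ by square
brackets.

Apply $\iota_l$ to the chain which links $A^{(l+1)}$ to $\iota_0(A^{(l+2)})$, and
take the direct sum over $l$. This shows that $\mathbf A$ and $\mathbf B$ are
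$(\ell,\eta_\nu)$--linked. Hence $[\mathbf A]=[\mathbf B]$.

Next define isometries $V_{l,t}:\ell^2(\N,K)\to\ell^2(\N,K^2)$ by
\[
   V_{l,t}(e_j\otimes f):=\cos t\;e_{2^l(4j-3)}\otimes(f,0)
                         +\sin t\;e_{2^l(4j-2)}\otimes(0,f).
\]
For different $l$ their ranges are orthogonal. If $i<j$, both coordinates
attached to $i$ precede both coordinates attached to $j$. Thus
\[
   I+\sum_{l\ge0}V_{l,t}\bigl(A^{(l+2)}-I\bigr)V_{l,t}^*,\qquad0\le t\le\pi/2,
\]
is a path in $\Gamma(K^2)$ from $\mathbf B\oplus I$ to $I\oplus\mathbf C$. Along
it $\rho\le\eps_\nu$, and it is Lipschitz uniformly in $\nu$. Hence
$[\mathbf B]=[\mathbf C]$.

Finally $\mathbf A=\iota_0(A^{(1)})\,\mathbf C$, so
$[u]=[\iota_0(A^{(1)})]=[\mathbf A]-[\mathbf C]=0$.
\end{proof}

To pass from $K$--theory to the group $\cU(\cQ)$ itself we use
Lemma~\ref{S3.2}\,(1). It is a form of the stability condition of Hjelmborg and
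R{\o}rdam \cite{HR}.

\begin{prop}\label{S3.6}
Every continuous map $f:S^d\to\cU(\cQ)$, $d\ge0$, extends to the ball $D^{d+1}$.
\end{prop}

\begin{proof}
Let $B\subset\cQ$ be a separable $C^*$--subalgebra and $h\in B$ a strictly
positive element. Lemma~\ref{S3.2}\,(1), with $k_\nu$ growing slowly enough, gives
an $x\in\cQ$ with polar decomposition $x=wh$ and $hx=0$. Then $Bw=0$, and by
\eqref{G3.1}
\[
   (b_{ij})\longmapsto b_{11}+b_{12}w^*+wb_{21}+wb_{22}w^*
\]
is a $*$--homomorphism $M_2(B)\to\cQ$. Its image is again separable. By iteration
we obtain for every $r$ a $*$--homomorphism $\phi:M_r(B)\to\cQ$ with
$\phi(b\oplus0)=b$.

By Bott periodicity \cite{Bla} and Proposition~\ref{S3.5} the map $f\oplus I$
extends to a map $F:D^{d+1}\to\cU(M_r(\cQ))$ for some $r$. The matrix entries of
the values of $F-I$ generate a separable algebra $B$. Then $I+\phi(F-I)$ extends
$f$.
\end{proof}

\section{The invertible group of a nest algebra}\label{sec4}

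\subsection{Constant multiplicity}
The Cholesky factorization contracts $\Gamma$, but the contraction is continuous
only with respect to $\rho$. Proposition~\ref{S3.6} allows us to make it norm
continuous, one skeleton at a time. Recall that a weak homotopy equivalence
between open subsets of Banach spaces is a homotopy equivalence \cite{Pal}.

\begin{theorem}\label{S4.1}
$\Gamma(K)$ is contractible for every Hilbert space $K$.
\end{theorem}

\begin{proof}
Let $\Sigma$ be a simplex and let $f:\partial\Sigma\to\Gamma$ be continuous. We
have to extend $f$ to $\Sigma$.

(1) Extend $f^*f$ to a continuous map $Q$ from $\Sigma$ into the convex set of
positive invertible operators. Let $C(x)$ be the Cholesky factor of $Q(x)$ and put
$g(x):=\widehat{C(x)}$. Then $g=f$ on $\partial\Sigma$. We have
\[
   \rho\bigl(\Delta(C(x))\Delta(C(y))^{-1}\bigr)\le\rho\bigl(C(x)C(y)^{-1}\bigr).
\]
So by \eqref{G2.2} the map $\Delta(C)^2$ is norm continuous, and with it
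$\Delta(C)$ and $g^*g$. Again by \eqref{G2.2},
\begin{equation}\label{G4.1}
   \rho\bigl(g(x)g(y)^{-1}\bigr)\to0\quad\text{uniformly as }|x-y|\to0.
\end{equation}

(2) Let $\tau_j$ be the $j$-th barycentric subdivision of $\Sigma$. For each
$p$--simplex $\sigma$ of $\tau_j$ choose a vertex $v_\sigma$ and an affine
parametrization $\chi_\sigma$ by the standard simplex $\Sigma^p$. By induction on
$p$ we construct, for all large $j$, a continuous map $F_j$ from the
$p$--skeleton of $\tau_j$ to $\Gamma$ which agrees with $f$ on $\partial\Sigma$.
We require that the maps
\[
   \varphi_\sigma:=(F_j\circ\chi_\sigma)\,g(v_\sigma)^{-1}:\Sigma^p\to\Gamma,
\]
indexed by the $p$--simplices of all these $\tau_j$, are equicontinuous, and that
$\rho\circ\varphi_\sigma\to0$ uniformly as $j\to\infty$. For simplices contained
in $\partial\Sigma$ this holds automatically. For $p=0$ we take $F_j=g$.

Suppose that $F_j$ is given on the $(p-1)$--skeleton. Arrange the $p$--simplices
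of all these $\tau_j$ which do not lie in $\partial\Sigma$ in one sequence. For
each of them $\varphi_\sigma$ is already defined on $\partial\Sigma^p$. On a face
$\sigma'$ it equals $\varphi_{\sigma'}\,g(v_{\sigma'})g(v_\sigma)^{-1}$, up to
parametrization. By the induction hypothesis and \eqref{G4.1}, the sequence
$(\varphi_\sigma)$ is a continuous map $\partial\Sigma^p\to I+\ell^\infty(\cT_0)$
whose class takes values in $\cU(\cQ)$.

By Proposition~\ref{S3.6} this class extends to a map $\Sigma^p\to\cU(\cQ)$. Lift
the extension continuously to $I+\ell^\infty(\cT_0)$ by the Bartle--Graves
theorem. On $\partial\Sigma^p$ the lift differs from $(\varphi_\sigma)$ by a
continuous map into $c_0(\cT_0)$. We extend this difference to $\Sigma^p$ and
subtract it. The result is an equicontinuous sequence of extensions
$\varphi_\sigma:\Sigma^p\to I+\cT_0$ with class in $\cU(\cQ)$. Since $\Sigma^p$
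is compact, all but finitely many of them take values in $\Gamma$, and
$\rho\circ\varphi_\sigma\to0$ uniformly. This defines $F_j$ on the $p$--skeleton
for large $j$.

For $p=\dim\Sigma$ any one of the maps $F_j$ is the required extension.
\end{proof}

\subsection{Arbitrary multiplicities}

\begin{proof}[Proof of Theorem \ref{ThmC}\,(1)]
Consider a partition of $\N$ into consecutive intervals, and let $\Delta'$ be the
diagonal map of the resulting coarser decomposition of $H$. Then
$A\mapsto(A\Delta'(A)^{-1},\Delta'(A))$ is a homeomorphism
\[
   \Gamma\longrightarrow\Gamma'\times\Gamma'',
\]
where $\Gamma'$ is the group $\Gamma$ of the coarser decomposition and
$\Gamma'':=\Delta'(\Gamma)$. So $\Gamma$ is contractible if and only if $\Gamma'$
and $\Gamma''$ are. Note that for a finite decomposition the group $\Gamma$ is an
affine space.

\emph{Case I: all $H_n$ are finite--dimensional.} We may assume $\dim H=\infty$.
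Then $\Gamma$ is the factor $\Gamma'$ of $\Gamma(\C)$ for a suitable partition,
and Theorem~\ref{S4.1} applies.

\emph{Case II: $H_n$ is finite--dimensional for $n>n_0$.} Use the partition
$\{1\},\dots,\{n_0\}$, $\{n\mid n>n_0\}$. Then $\Gamma'$ is an affine space and
$\Gamma''$ is covered by Case I.

\emph{Case III: infinitely many $H_n$ are infinite--dimensional.} Let the
intervals end exactly at these $n$. Then $\Gamma'\cong\Gamma(\ell^2)$ is
contractible. The elements of $\Gamma''$ are direct sums of blocks
$\left(\begin{smallmatrix}A_j&B_j\\0&I\end{smallmatrix}\right)$, where $A_j$ acts
on the finite--dimensional summands of the $j$-th interval. Scaling all $B_j$ to
$0$ deforms $\Gamma''$ onto the group of the $\bigoplus A_j$. This is a factor
$\Gamma''$ of a group from Case I, hence it is contractible.
\end{proof}

The invertible group of the von Neumann algebra $\Delta(\cT)$ is connected.
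Hence $G\cT$ is connected. For matrices this has the following consequence.

\begin{cor}\label{S4.2}
For every $R$ there is an $\ell$ such that every invertible block upper
triangular matrix $A$ of any size with $\rho(A)\le R$ is a product of $\ell$
matrices $A_i$ of the same shape with $\|A_i-I\|\le1/2$. The same $\ell$ works for
$G\cT$ whenever the summands are finite--dimensional and indexed by an interval
of $\Z$.
\end{cor}

\begin{proof}
If the first claim fails, choose a counterexample for every $\ell$ and arrange
them one after the other along the diagonal. We obtain an element of a connected
group $G\cT$. It is a finite product of elements within $1/2$ of $I$. Compression
to the individual blocks is multiplicative and gives a contradiction.

For the second claim factor the compressions of $A$ to an exhausting sequence of
finite intervals. Along a subsequence all $\ell$ factors converge entrywise. The
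entries of a product of triangular matrices are finite sums, so the limits factor
$A$.
\end{proof}

\subsection{Arbitrary nests}
An \emph{atom} of a nest $\cN$ is a space $N_+\ominus N$, where $N_+$ is the
immediate successor of $N$ in $\cN$. By \cite{DOP} the group $G\cT(\cN)$ is
connected if $\cN$ has no isolated atom of finite dimension. We need this only
when for every finite--dimensional atom $N_+\ominus N$ the space $N$ is a limit of
smaller members of $\cN$ and $N_+$ is a limit of larger ones.

\begin{proof}[Proof of Theorem \ref{ThmC}\,(2)]
(1) Let $\cN'\subset\cN$ be a subnest, and let $Q_j$ be the projections onto those
atoms of $\cN'$ which are subdivided by $\cN$. Then
\[
   \Delta'(A):=\sum_jQ_jAQ_j+I-\sum_jQ_j
\]
is an idempotent homomorphism of $G\cT(\cN')$. Its kernel is a retract of
$G\cT(\cN')$ and is contained in $G\cT(\cN)$. Hence $G\cT(\cN)$ is connected if
$G\cT(\cN')$ and $\Delta'(G\cT(\cN))$ are.

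(2) Call two members of $\cN$ equivalent if they differ by a finite--dimensional
space. Each class $c$ is order isomorphic to an interval of $\Z$. Let $\cN'$ be
obtained by deleting, for every $c$, all members strictly between $\inf c$ and
$\sup c$. By Corollary~\ref{S4.2} the group $\Delta'(G\cT(\cN))$ is connected. So
we may replace $\cN$ by $\cN'$, in which no two finite--dimensional atoms are
adjacent.

(3) Now merge every finite--dimensional atom which is adjacent to an atom with one
such neighbour. Each new atom is infinite--dimensional and consists of at most
three old ones. Scaling the off--diagonal blocks deforms the corresponding group
$\Delta'(G\cT(\cN'))$ onto the invertible group of a von Neumann algebra, so it is
connected. By (1) we may therefore assume that no finite--dimensional atom is
adjacent to an atom.

A finite--dimensional first or last atom can be split off, again by scaling the
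off--diagonal block. The remaining nest is covered by \cite{DOP}.
\end{proof}

\section{Self--adjoint operators with fixed domain}\label{sec5}

\subsection{A scale of Banach algebras}
We return to the decomposition \eqref{G1.1}. For a matrix $a=(a_{ij})$ and real
$r$ put
\[
   \sigma_r(a):=\bigl(2^{r(i-j)}a_{ij}\bigr)=\Lambda^ra\Lambda^{-r}.
\]
Then $\sigma_r(a^*)=\sigma_{-r}(a)^*$. For bounded $a$ and $r\ge0$ the matrix
$\sigma_r(a)$ is bounded if and only if $a$ preserves $\cD(\Lambda^r)$. It follows
that for every real $r$ the map $\sigma_r$ is multiplicative on the bounded
operators $a$ for which $\sigma_r(a)$ is bounded.

For $s>0$ let $\cA_s$ be the set of matrices with
$\|a\|_s:=\max_\pm\|\sigma_{\pm s}(a)\|<\infty$. The $j$-th diagonal of
$a\in\cA_s$ has norm at most $2^{-s|j|}\|a\|_s$. Summation over the diagonals
gives the following facts.
\begin{enumerate}
\item[(a)] $\cA_s$ is a Banach algebra, continuously and densely embedded in
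$\cA$. For $a\in\cA_s$ the map $r\mapsto\sigma_r(a)$ is norm continuous on
$(-s,s)$.
\item[(b)] $\sigma_{-s}$ is an isomorphism from $\cT_s:=\cT\cap\cA_s$ onto $\cT$.
For $b\in\cT_s$ the matrix $\sigma_r(b^*)$ is bounded for all $r\le s$.
\item[(c)] Let $x_+$ be the upper triangular part of $x\in\cA_s$ and
$x_-:=x-x_+$. Then $x\mapsto x_+$ and $x\mapsto x_-^*$ are bounded maps
$\cA_s\to\cT_s$.
\end{enumerate}
For (c) note that $\sigma_{-s}(x_-)$ and $\sigma_s(x_+)$ are absolutely
convergent sums of diagonals.

By (b) and Theorem~\ref{ThmC}\,(1) the invertible diagonal operators are a
deformation retract of every $G\cT_s$. Hence
\begin{equation}\label{G5.1}
   G\cT_{2s}\hookrightarrow G\cT_s\quad\text{is a homotopy equivalence.}
\end{equation}

Let $\cK_0$ be the space of self--adjoint operators $k$ of finite rank with
$k=P_nkP_n$ for some $n$. Note that $b\cK_0b^*\subset\cK_0$ for $b\in\cT$. Let
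$Y_s$ be the set of self--adjoint elements which are invertible in $\cA_s$, and
$Z_s:=Y_s+\cK_0$. Both are open in $\cA_s^{\sa}$.

\begin{lemma}\label{S5.1}
$T\mapsto\Lambda^{-1}T\Lambda^{-1}$ is a homeomorphism from $G\bsa(W,H)$ onto
$Y_1$ and from $\cF\bsa(W,H)$ onto $Z_1$. Moreover
$\cF\cA^{\sa}=G\cA^{\sa}+\cK_0$.
\end{lemma}

\begin{proof}
For $a=\Lambda^{-1}T\Lambda^{-1}$ we have $\sigma_1(a)=T\Lambda^{-2}$. So our map
is an isomorphism from the Banach space of bounded symmetric maps $W\to H$ onto
$\cA_1^{\sa}$. Such a $T$ is self--adjoint and invertible if and only if it maps
$W$ bijectively onto $H$. In this case $\Lambda T^{-1}\Lambda$ is an inverse of $a$
in $\cA_1$. Conversely, $a\in Y_1$ implies that $T\Lambda^{-2}$ is invertible.

If $T$ is self--adjoint and Fredholm and $\Pi$ is the projection onto its kernel,
then $T+\Pi$ is invertible. Hence so is $T+P_n\Pi P_n$ for large $n$. This proves
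the remaining claims.
\end{proof}

\subsection{The homotopy type}
The algebra $\cA_s$ is in general not closed under inversion in $\cA$, so density
alone does not prove Theorem~\ref{ThmA}. The next proposition is in the spirit of
Bost's Oka principle \cite{Bos}. However, $r\mapsto\sigma_r(a)$ need not be norm
continuous at $r=\pm s$, and this is why Theorem~\ref{ThmC} is needed.

\begin{prop}\label{S5.2}
The inclusions $Y_{2s}\hookrightarrow Y_s$ and $Z_{2s}\hookrightarrow Z_s$ are
weak homotopy equivalences.
\end{prop}

\begin{proof}
We write $b^{-*}:=(b^{-1})^*$. We claim that
\[
   \mu:G\cT_s\times Z_{2s}\longrightarrow Z_s,\qquad\mu(b,a):=bab^*,
\]
is a principal bundle for the action $(b,a)\cdot g=(bg,g^{-1}ag^{-*})$ of
$G\cT_{2s}$, and likewise with $Y$ in place of $Z$. For $Y$ take $k=0$ in what
follows.

(1) \emph{$\mu$ is surjective.} Let $a\in Y_s$ and $c:=\sigma_{-s}(a)$.
Lemma~\ref{S2.1}, applied to $(cc^*)^{-1}$, gives a factorization $c=\beta u$ with
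$\beta\in G\cT$ and $u$ unitary. The matrices $\sigma_s(\beta^{\pm1})$ and
$\sigma_s(c^{\pm1})=a^{\pm1}$ are bounded, hence so are $\sigma_s(u^{\pm1})$.
Since $u$ is unitary, $\sigma_{-s}(u^{\pm1})$ are bounded as well. Put
\[
   b:=\sigma_s(\beta)\in G\cT_s,\qquad a':=b^{-1}ab^{-*}=\sigma_s(u)\,b^{-*}.
\]
By (b) the matrices $\sigma_{-2s}(a')$ and $\sigma_{-2s}(a'^{-1})$ are bounded. As
$a'$ is self--adjoint we conclude that $a'\in Y_{2s}$. For $k\in\cK_0$ we have
$a+k=\mu(b,a'+b^{-1}kb^{-*})$.

(2) \emph{The fibres are the orbits.} Let $bab^*=a'$ with $a,a'\in Z_{2s}$ and
$b\in G\cT_s$. Write $a=a_0+k$ with $a_0\in Y_{2s}$ and $k\in\cK_0$. Then
\[
   b=(a'-bkb^*)\,b^{-*}a_0^{-1}.
\]
By (b) this shows that $\sigma_{-2s}(b)$ is bounded. Since $k$ can be kept fixed
locally, it also shows that $\sigma_{-2s}(b)$ depends continuously on $(b,a,a')$.
The same applies to $b^{-1}$. So $b$ lies in $G\cT_{2s}$ and is continuous as a
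map into this group.

(3) \emph{$\mu$ has local sections.} By (1) and equivariance it suffices to show
that the derivative of $\mu$ at $(I,a)$,
\[
   \cT_s\times\cA_{2s}^{\sa}\to\cA_s^{\sa},\qquad(x,y)\mapsto xa+ax^*+y,
\]
has a bounded right inverse. Write $a=a_0+k$ as before. Given
$z\in\cA_s^{\sa}$ put
\[
   x:=(za_0^{-1})_+,\qquad y:=z-xa-ax^*=(za_0^{-1})_-\,a_0-xk-ax^*.
\]
Then $y$ is self--adjoint. By (b) and (c) the last expression gives
$\|\sigma_{-2s}(y)\|\le C\|z\|_s$. The claim is proved.

The restriction $\mu:G\cT_{2s}\times Z_{2s}\to Z_{2s}$ is a trivial principal
bundle with the same group. Its inclusion into $G\cT_s\times Z_{2s}$ is
equivariant, and by \eqref{G5.1} it is a homotopy equivalence of total spaces.
Hence the map of base spaces is a weak homotopy equivalence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmA}]
Let $a\in\cA_1^{\sa}$ be invertible on $H$. By (a) the operator $\sigma_r(a)$ is
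invertible for small $r>0$. Then $a^{-1}$ preserves $\cD(\Lambda^r)$, so
$a\in Y_r$. The sets $Y_r\cap\cA_1$ and $Z_r\cap\cA_1$ are open in $\cA_1^{\sa}$
and increase as $r$ decreases. In view of Lemma~\ref{S5.1}, every compact subset
of $\cA_1^{\sa}$ which consists of Fredholm operators lies in $Z_r$ for some
$r=2^{-j}$.

Now let $f:D^d\to\cF\cA^{\sa}$ be continuous and suppose that its restriction to
the boundary is a continuous map into $Z_1$. Since $\cA_1$ is dense in $\cA$, a
partition of unity gives a continuous map $f':D^d\to\cA_1^{\sa}$ which equals $f$
on the boundary and is uniformly close to $f$ in $\cA$. It is linearly homotopic
to $f$ in $\cF\cA^{\sa}$, and it takes values in some $Z_r$ with $r=2^{-j}$. By
Proposition~\ref{S5.2} it can be deformed, relative to the boundary, to a
continuous map into $Z_1$. Thus $Z_1\to\cF\cA^{\sa}$ is a weak homotopy
equivalence, and hence a homotopy equivalence. The same argument applies to
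$Y_1\to G\cA^{\sa}$.

By the Bartle--Graves theorem $\cF\cA^{\sa}\to G(\cA/\cK)^{\sa}$ is a homotopy
equivalence. In a unital $C^*$--algebra the invertible self--adjoint elements
deform linearly onto the symmetries $2p-I$. This proves the last statement.
\end{proof}

\begin{remark}\label{S5.3}
By Theorem~\ref{ThmA} the positive operators in $G\bsa(W,H)$ form a contractible
space. This special case is equivalent to Theorem~\ref{ThmC}\,(1).

Indeed, let $a\in Y_1$ be positive. By Lemma~\ref{S2.1} there is a unique
$b\in G\cT$ with $a=bb^*$ and $\Delta(b)>0$. The identities $b=ab^{-*}$ and
$b^{-1}=b^*a^{-1}$ show that $b\in G\cT_1$. By (c) and the implicit function
theorem $b$ depends continuously on $a$. So the positive part of $Y_1$ is
homeomorphic to the product of $\Gamma$ with the convex set of positive invertible
diagonal operators. For $D=\diag(1,4,4^2,\dots)$ the group $\Gamma$ is
$\Gamma(\C)$.
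\end{remark}

\subsection{The path components}
From now on let $W\hookrightarrow H$ be compact, i.e. $\dim H_n<\infty$ for all
$n$. The next proof is an approximate version of the familiar factorization of a
banded unitary into two block diagonal ones, cf.\ \cite{GNVW}.

\begin{lemma}\label{S5.4}
The invertible group of $\cA$ is connected.
\end{lemma}

\begin{proof}
It suffices to consider a unitary $u\in\cA$. Let $\eps$ be small. Choose $R\ge1$
and $u_0$ with $\|u-u_0\|<\eps$ and $E_iu_0E_j=0$ for $|i-j|>R$. For $m\ge1$ put
\[
   p_m:=P_{4mR},\qquad p_m^\pm:=P_{(4m\pm2)R},\qquad q_m:=p_m^+-p_m^-.
\]
Then $\|(I-up_mu^*)p_m^-\|\le\eps$ and $\|up_mu^*(I-p_m^+)\|\le\eps$. Hence
$up_mu^*=p_m^-+e_m+O(\eps)$ with a projection $e_m\le q_m$. Here and below the
constants are absolute. Comparing ranks we find a unitary $v_m$ of $q_mH$ with
$v_me_mv_m^*=p_mq_m$. Let $v:=I\oplus\bigoplus_mv_m$. Then
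$[vu,p_m]=O(\eps)$ for all $m$.

With respect to the decomposition of $H$ given by the $p_m$, the operator $vu_0$
has at most five non--zero diagonals, and its off--diagonal blocks are $O(\eps)$.
So $vu$ is within $O(\eps)$ of a block diagonal operator $w$, which is invertible.
Each of $v$ and $w$ lies in a von Neumann algebra contained in $\cA$, and hence in
the identity component.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmB}]
Both eigenvalue conditions are equivalence relations. We write
$T=\Lambda a\Lambda$ and $T'=\Lambda a'\Lambda$.

(1) If $a'$ is close to $a\in Y_1$, the binomial series defines
$e:=(a^{-1}a')^{1/2}\in G\cA_1$. It satisfies $e^*a=ae$, hence $a'=e^*ae$. So
$T'^{-1}=c^{-1}T^{-1}c^{-*}$ with the bounded invertible operator
$c:=\sigma_{-1}(e)$. By the min--max principle $T$ and $T'$ have equally many
positive eigenvalues, and the quotient of the $j$-th ones lies between
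$\|c^{-1}\|^{-2}$ and $\|c\|^2$. The same holds for the negative eigenvalues. Thus
the equivalence classes are open, and the condition is necessary.

Conversely, assume the condition, and let $(\phi_j)$, $(\phi_j')$ be corresponding
orthonormal bases of eigenvectors. Define $c$ by
$c\phi_j':=(\lambda_j'/\lambda_j)^{1/2}\phi_j$. Then $c$ is invertible on $H$, it
maps $W=\cD(T')$ onto $W=\cD(T)$, and $T'=c^*Tc$. So $e:=\sigma_1(c)$ lies in
$G\cA_1$ and $a'=e^*ae$. By Lemma~\ref{S5.4} the elements $a$ and $a'$ are
connected in $G\cA^{\sa}$. By Theorem~\ref{ThmA} the operators $T$ and $T'$ are
connected in $G\bsa(W,H)$.

(2) For real $t$ the operators $T$ and $T-t$ satisfy the condition of (2). Choosing
$t\notin\spec T$ and applying (1) near $T-t$, we see that the equivalence classes
are open. Conversely, assume the condition. Move the finitely many exceptional
eigenvalues of $T$ and of $T'$ linearly to $1$, keeping the eigenvectors fixed.
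Then (1) applies.
\end{proof}

\appendix
\section{A selection estimate}

We use the following theorem \cite[Thm.~1.4]{MSS}.

\begin{theorem}[Marcus, Spielman, Srivastava]\label{SA.1}
Let $w_1,\dots,w_m$ be independent random vectors in $\C^d$, each taking finitely
many values, with $\sum_i\mathbb E\,w_iw_i^*=I$ and
$\mathbb E\|w_i\|^2\le\delta$. Then $\|\sum_iw_iw_i^*\|\le(1+\sqrt\delta)^2$ with
positive probability.
\end{theorem}

Consequences of the following kind are known. Repeated halving is used by Nitzan,
Olevskii, and Ulanovskii \cite{NOU}, and the selection from prescribed blocks by
Bownik and Londner \cite{BL} and Bownik \cite{Bow}. We include a proof of the form
we need.

\begin{prop}\label{SA.2}
Let $(v_i)_{i\in X}$ be a countable family of vectors in a Hilbert space with
$\|v_i\|^2\le\theta$, and put $T_S:=\sum_{i\in S}v_iv_i^*$ for $S\subset X$. Let
$X$ be partitioned into blocks of $k=2^q$ elements. Assume $T_X\le1/2$ and
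$20\sqrt{k\theta}\le1/2$. Then there is a set $S$ which contains exactly one
element of each block and satisfies
\[
   \|kT_S-T_X\|\le20\sqrt{k\theta}.
\]
\end{prop}

\begin{proof}
(1) First let $X$ be partitioned into pairs, and assume only $T_X\le I$ and
$0<\theta\le1$. We claim that there is an $S$, containing one element of each
pair, with
\begin{equation}\label{GA.1}
   2T_S\le T_X+8\sqrt\theta,\qquad2T_{X\setminus S}\le T_X+8\sqrt\theta.
\end{equation}
This implies $\|2T_S-T_X\|\le8\sqrt\theta$.

Let $X$ be finite and let $V$ be the span of the $v_i$. For each pair $\{i,i'\}$
let $w$ be a random vector in $V\oplus V$ which takes the four values
$\sqrt2(v_i,\pm v_{i'})$, $\sqrt2(v_{i'},\pm v_i)$ with equal probability,
independently of the other pairs. Then $\|w\|^2\le4\theta$, and the expectations
of $ww^*$ add up to $T_X\oplus T_X$. Add finitely many constant vectors with
$\|w\|^2\le4\theta$ whose $ww^*$ add up to $(I-T_X)\oplus(I-T_X)$. Take an outcome
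as in Theorem~\ref{SA.1}, and let $S$ consist of the indices placed in the first
summand. Compression to the two summands shows that $2T_S+I-T_X$ and
$2T_{X\setminus S}+I-T_X$ are at most $(1+2\sqrt\theta)^2\le1+8\sqrt\theta$. This
is \eqref{GA.1}.

For infinite $X$ apply this to the first $n$ pairs, and pass to a subsequence
along which the choice in every pair stabilizes. The inequalities \eqref{GA.1}
then hold for all finite partial sums of the left hand sides, and hence in the
limit.

(2) Apply (1) $q$ times, always pairing indices within a block. In step
$j=0,\dots,q-1$ we use the remaining vectors multiplied by $2^{j/2}$. The total
error is at most
\[
   \sum_{j=0}^{q-1}8\sqrt{2^j\theta}\le20\sqrt{k\theta}\le1/2.
\]
In particular the hypotheses of (1) hold at every step.
\end{proof}

\end{document}
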